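\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}{Question}
\newenvironment{clproof}{\begin{list}{}{\setlength{\leftmargin}{3mm}}\item{\it Proof.} }{\hfill$\lozenge$\end{list}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\tw}{\mathsf{tw}}
\newcommand{\rtw}{\mathsf{rtw}}
\newcommand{\ltw}{\mathsf{ltw}}
\newcommand{\NP}{\textsf{NP}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Wn}{W_{\mathrm{node}}}
\newcommand{\Wc}{W_{\mathrm{cl}}}
\newcommand{\Wf}{W_{\mathrm{fire}}}

\title{Approximating the product structure of a graph in polynomial time}
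\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{row tree-width} of a graph $G$ is the least tree-width of a graph $H$ such that $G$ embeds into the strong product $H\boxtimes P$ of $H$ and a path.
We give a randomized polynomial-time algorithm that finds such an embedding for every $n$-vertex graph, with tree-width within a factor $\log^{O(1)}n$ of the optimum.
The same algorithm approximates layered tree-width.

The main tool is a method for finding a cut that is cheap under many cost functions at once.
It also gives polynomial-time polylogarithmic approximations for robust $s$-$t$ cut, robust multicut, and min-max correlation clustering on general weighted graphs.

Finally, we show that a polylogarithmic loss is necessary unless \NP{} has quasi-polynomial-time algorithms.
Moreover, unless $\textsf{P}=\NP$, for no constant $c$ can row tree-width $1$ be distinguished in polynomial time from row tree-width greater than $c$.
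This answers a question of An, Im, Kim, and Lee in the negative.
\end{abstract}

\section{Introduction}

Product structure theory describes a complicated graph as a subgraph of $H\boxtimes P$, where $H$ has small tree-width and $P$ is a path.
Dujmovi\'c, Joret, Micek, Morin, Ueckerdt, and Wood~\cite{DJMMUW} proved that planar graphs have such a description, and the same is now known for many other classes.
Algorithms that use this description, for instance to compute queue layouts or to solve edge deletion problems~\cite{AIKL}, take the embedding as part of their input.
For planar graphs it can be found in linear time~\cite{BMO}.
In this paper, we study how to find it when nothing but the graph is given.

\medskip
\noindent
\fbox{\parbox{0.97\textwidth}{
\textsc{Product Structure}\\
\textbf{Input:} A graph $G$\\
\textbf{Task:} Find a graph $H$, a path $P$, and an embedding of $G$ into $H\boxtimes P$, minimizing $\tw(H)$
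}}
\medskip

The optimum is the \emph{row tree-width} $\rtw(G)$.
A close relative is the \emph{layered tree-width} $\ltw(G)$~\cite{DMW,Sha}, defined in Section~\ref{sec:prelim}.
It satisfies $\ltw(G)\le\rtw(G)+1$, but no function of $\ltw(G)$ bounds $\rtw(G)$~\cite{BDJMW}.

Biedl, Eppstein, and Ueckerdt~\cite{BEU} proved that deciding whether $\rtw(G)\le1$ is \NP-hard.
Applications only need an approximate solution, and An, Im, Kim, and Lee~\cite[Question~1]{AIKL} asked whether one can be computed efficiently.
Specifically, they asked for a fixed-parameter algorithm that achieves tree-width $f(\rtw(G))$ for some computable function $f$.
We know of no earlier algorithm for general graphs that does substantially better than ignoring the path.
Since $\tw(G)=O(\sqrt{\ltw(G)\,n})$~\cite{DMW}, this loses a factor of about $\sqrt n$.

Our main result reduces the loss to a polylogarithmic factor.

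\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given a graph $G$ on $n\ge2$ vertices, computes in expected polynomial time a graph $H$, a path $P$, and an embedding of $G$ into $H\boxtimes P$ such that
\[\tw(H)=O(\ltw(G)\cdot\log^{C}n),\]
where $C$ is an absolute constant.
\end{theorem}

Thus both row and layered tree-width can be approximated within a factor $O(\log^Cn)$.
The proof gives $C=75$ and a polynomial of large degree; we have not tried to optimize either.

\subsection{Cuts with many cost functions}

To prove Theorem~\ref{thm:main}, we look for balanced separators that have few vertices in every ball of $G$.
Each ball imposes its own budget, so we need a cut that is cheap under many cost functions.
Standard rounding methods bound each cost in expectation, but every single outcome may be expensive for one of them.

Let $w_1,\dots,w_m\colon V(G)\to\mathbb Q_{\ge0}$.
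A set $S\subseteq V(G)$ is \emph{$\beta$-light} if $w_\ell(S)\le\beta$ for every $\ell$.
Let $\delta_S(u,v)=0$ if $u=v$ or if $u$ and $v$ lie in the same component of $G\setminus S$, and let $\delta_S(u,v)=1$ otherwise.
The following theorem is the technical core of the paper.

\begin{theorem}\label{thm:cut}
There is a randomized algorithm with expected polynomial running time that, given a graph $G$ on at most $n$ vertices, functions $w_1,\dots,w_m$, and a system $\Lambda$ of rational linear inequalities in variables $d(u,v)$ for $u,v\in V(G)$, either
\begin{itemize}
\item correctly reports that there is no $1$-light set $S$ such that $\delta_S$ satisfies $\Lambda$, or
\item returns a pseudometric $d$ with values in $[0,1]$ that satisfies $\Lambda$, and a $\beta$-light set $S$ such that every component of $G\setminus S$ has $d$-diameter at most $1/4$.
\end{itemize}
Here $\beta=O(\log^{68}n\cdot\log(mn))$.
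\end{theorem}

It has consequences outside product structure theory.
In \textsc{Min-Max Partition}, we are given an $n$-element set, a list of pairs that must be separated, and $m$ scenarios.
In scenario $\ell$, a pair $uv$ costs $c^+_\ell(uv)\ge0$ if it is separated and $c^-_\ell(uv)\ge0$ otherwise.
We seek a partition that minimizes the largest total cost of a scenario.

\begin{corollary}\label{cor:partition}
\textsc{Min-Max Partition} has a randomized polynomial-time approximation algorithm with ratio $\log^{O(1)}n\cdot\log(mn)$.
\end{corollary}

This covers robust $s$-$t$ cut~\cite{ABV,KZ} and robust multicut.
With one scenario for each vertex, it covers \textsc{Min Max $s$-$t$ Cut} and min-max correlation clustering on general weighted graphs.
For these two problems, the best published ratio that we know of is the $O(\sqrt n)$ of Charikar, Gupta, and Schwartz~\cite{CGS}.

The proof of Theorem~\ref{thm:cut} rests on two ideas.
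The first concerns rounding.
Think of $d(u,v)$ as the probability that a random light cut separates $u$ from $v$.
Every Lipschitz function can be approximated, with almost no increase in its Lipschitz constant, by pieces of the form $\frac12(d(\cdot,a)-d(\cdot,b))+\text{const}$, where $a$ and $b$ are close.
Such a piece depends only on the cuts that separate $a$ from $b$, and these have small total probability.
Hence cutting along a level set splits into subproblems, each of which is cheap under \emph{every} cost function.
We round them independently and recursively, so the total costs are concentrated.

A linear program that contains all possible subproblems has quasi-polynomial size.
The second idea is to add subproblems only when they are needed.
Each addition may change the solution and create new needs.
We show that if the solution is always chosen to minimize a suitable convex function, then only polynomially many subproblems are ever created.

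\subsection{Tightness of Theorem~\ref{thm:main}}

The dependence on $n$ in Theorem~\ref{thm:main} cannot be removed.

\begin{theorem}\label{thm:hard}
Let $c\ge1$ be an integer and let $0<\alpha<1$.
\begin{enumerate}[label=(\roman*)]
\item Unless $\textsf{P}=\NP$, no polynomial-time algorithm distinguishes graphs with $\rtw(G)\le1$ from graphs with $\ltw(G)>c$.
\item Unless \NP{} has quasi-polynomial-time algorithms, no quasi-polynomial-time algorithm distinguishes $n$-vertex graphs with $\rtw(G)\le5$ from those with $\ltw(G)>(\log n)^{1-\alpha}$.
\end{enumerate}
\end{theorem}

Both statements hold for randomized algorithms under the corresponding randomized assumptions.
Part~(i) with $c=f(1)+1$ rules out the algorithm asked for in~\cite{AIKL}, even with running time $n^{g(\rtw(G))}$ for an arbitrary function $g$.
Part~(ii) and Theorem~\ref{thm:main} show that the best approximation ratio for \textsc{Product Structure} is $(\log n)^{\Theta(1)}$.

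\subsection{Related works}

\subparagraph{Inapproximability.}
Row and layered tree-width are at least as hard to approximate as tree-width, up to a constant factor~\cite{BEU}.
With a recent theorem of Bonnet~\cite{Bon}, this excludes constant ratios unless $\textsf P=\NP$.
That argument needs instances of unbounded width, so it does not address fixed-parameter approximation.

\subparagraph{Robust paths.}
Li, Xu, and Zhang~\cite{LXZ} gave a polylogarithmic approximation for robust $s$-$t$ \emph{path} in quasi-polynomial time, and a nearly matching lower bound appears in~\cite{CMM}.
As in~\cite{LXZ}, we impose the budgets on every subproblem and bound exponential moments.
A path splits into subproblems at a vertex; for cuts, finding such a splitting is the main difficulty.

\subparagraph{Local density.}
Feige~\cite{Fei} showed that a graph with $O(r)$ vertices in every ball of radius $r$ has polylogarithmic bandwidth.
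Lemma~\ref{lem:layering} is his counting argument, applied to random functions of the kind used by Rao~\cite{Rao}.
These tools were used together with product structure in~\cite{Fans}.

\subparagraph{Other techniques.}
Our linear program is a form of lift-and-project~\cite{SA}.
The approximation of Lipschitz functions uses a smoothed version of the classical McShane--Whitney envelopes, and the exponential shifts are due to Miller, Peng, and Xu~\cite{MPX}.
The running time analysis is an energy argument in the spirit of Frieze and Kannan~\cite{FK}, combined with the dyadic decomposition from the Rademacher--Menshov inequality.

\subsection*{Organization}
Section~\ref{sec:prelim} contains definitions and two basic tools.
Section~\ref{sec:product} derives Theorem~\ref{thm:main} from Theorem~\ref{thm:cut}.
Section~\ref{sec:cut} proves Theorem~\ref{thm:cut} and Corollary~\ref{cor:partition}, and Section~\ref{sec:hard} proves Theorem~\ref{thm:hard}.
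Section~\ref{sec:end} lists open problems.

\subsection*{Model of Computation}
All our linear programs have rational coefficients of polynomial bit length.
We describe the randomized steps with real numbers.
These are only used in comparisons, which polynomially many bits decide except with negligible probability.
The outcome of each randomized step can be checked, so a step that fails is repeated.

\section{Preliminaries}\label{sec:prelim}

Let $[n]=\{1,\dots,n\}$.
In Sections~\ref{sec:prelim}--\ref{sec:cut}, $n$ is an upper bound on the number of vertices, and we may assume that it exceeds a sufficiently large constant.
We put $L=\lceil\log_2n\rceil$.

\subparagraph{Products and layerings.}
The \emph{strong product} $H\boxtimes P$ has vertex set $V(H)\times V(P)$, and two distinct vertices are adjacent if they are equal or adjacent in each coordinate.
An \emph{embedding} is an injective homomorphism.
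A \emph{layering} assigns integers to the vertices so that the values of adjacent vertices differ by at most one; a \emph{layer} is the set of vertices with a given value.
The \emph{layered tree-width} is the least $k$ for which there are a layering and a tree-decomposition such that every bag has at most $k$ vertices in every layer.

\subparagraph{Tree-decompositions.}
We use three standard facts about a tree-decomposition of $G$.
\begin{enumerate}[label=(T\arabic*)]
\item For every $X\subseteq V(G)$, deleting some bag from $G[X]$ leaves components of size at most $|X|/2$.
\item If no bag contains both $u$ and $v$, then some subset of a bag avoids $u$ and $v$ and separates them.
\item If every two vertices of a set share a bag, then some bag contains the whole set.
\end{enumerate}

\begin{observation}\label{obs:elim}
Fix a layering of $G$.
Suppose that $G$ is emptied in $h$ steps, each of which deletes from every current component a set with at most $k$ vertices in each layer.
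Then we can efficiently embed $G$ into $H\boxtimes P$ with $\tw(H)\le hk-1$.
\end{observation}
\begin{proof}
Split each deleted set into at most $k$ parts with at most one vertex per layer.
Obtain $H$ by identifying the vertices of each part, and map every vertex to its part and its layer.
The deleted sets form a rooted forest with at most $h$ levels, and every edge of $G$ lies within a set or joins a set to an ancestor.
As the bag of a set, take its parts and those of its ancestors.
\end{proof}

\subparagraph{Exponential shifts.}
The following lemma is from~\cite{MPX,MPVX}.

\begin{lemma}\label{lem:shift}
Let $y_1,\dots,y_r\in\mathbb R$ and let $\xi_1,\dots,\xi_r$ be independent exponential variables of rate $\mu$.
Let $Z$ be the number of values $y_i-\xi_i$ within $\delta$ of the smallest one.
Then $\Pr(Z>j)\le(1-e^{-\mu\delta})^j$ for every integer $j\ge0$.
In particular $\E Z\le e^{\mu\delta}$, and $\Pr(Z>j)\le8^{-j}$ if $\mu\delta\le1/8$.
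\end{lemma}
\begin{proof}
Assume $j<r$.
Condition on the $(j+1)$st smallest value $y$ and on the indices of the $j$ smaller values.
By memorylessness, each of these is independently below $y-\delta$ with probability at least $e^{-\mu\delta}$.
If $Z>j$, then none of them is.
\end{proof}

\subparagraph{Average distances.}
We identify a vertex, or a nonempty set of vertices, with the uniform distribution on it.
For a pseudometric $d$ and distributions $a,b$, let $d(a,b)=\sum_{u,v}a(u)b(v)d(u,v)$.
The triangle inequality still holds, although $d(a,a)$ may be positive.
Similarly, $f(a)$ denotes the mean of a function $f$ under $a$.

\section{Computing a product structure using light separators}\label{sec:product}

Let $B(u,r)$ be the set of vertices at distance at most $r$ from $u$ in $G$.
A set $S$ is \emph{$K$-sparse} if $|S\cap B(u,r)|\le Kr$ for every vertex $u$ and integer $r\ge1$.
This notion does not refer to a layering, and the next lemma lets us choose the layering last.

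\begin{lemma}\label{lem:layering}
Given a connected graph $G$ and a partition of $V(G)$ into $K$-sparse sets, where $K\ge1$, we can find in expected polynomial time a layering in which every part has $O(KL^5)$ vertices in each layer.
\end{lemma}
\begin{proof}
For each $i\in\{0,\dots,L-1\}$, construct $L$ independent partitions of $V(G)$ into \emph{cells of scale $i$} as follows.
Draw exponential variables $\xi_u$ of rate $12L/2^i$, and assign each $v$ to the vertex $u$ that minimizes $\dist_G(v,u)-\xi_u$.
For a cell $C$, let
\[\phi_C(v)=\min\{\dist_G(v,V(G)\setminus C),\,2^i\}.\]
With probability $1-o(1)$, all shifts at each scale $i$ are at most $2^i/4$, so the cells of scale $i$ have diameter less than $2^i$ in $\dist_G$.
By Lemma~\ref{lem:shift} with $j=1$ and $\delta=2^i/(96L)$, in each partition the cell $C$ of $v$ satisfies $\phi_C(v)\ge2^i/(200L)$ with probability at least $7/8$.
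So with probability $1-o(1)$, every vertex has such a cell at every scale.
Fix partitions with both properties.

Let $\phi=\sum_Cz_C\phi_C$, where the $z_C$ are independent and uniform in $[0,1]$.
Along an edge, the contribution of each of the $L^2$ partitions changes by at most one.
Hence $\lfloor\phi/L^2\rfloor$ is a layering.

Let $v_0,\dots,v_L$ be distinct vertices of one part, and let $r_j=\dist_G(v_j,\{v_0,\dots,v_{j-1}\})$ for $j\in[L]$.
At scale $\lfloor\log_2r_j\rfloor$ there is a cell $C_j$ with $\phi_{C_j}(v_j)\ge r_j/(400L)$, and it contains none of $v_0,\dots,v_{j-1}$.
Fix all other coefficients and reveal $z_{C_1},\dots,z_{C_L}$ in order.
Then $\phi(v_0)$ is known at the start and $\phi(v_j)$ is determined at step $j$.
So all the vertices lie in one layer with probability at most $\prod_j(800L^3/r_j)$.

If $S$ is $K$-sparse, then grouping distances by powers of two gives $\sum_{v\in S\setminus\{u\}}1/\dist_G(u,v)\le2KL$.
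Thus, for fixed $v_0,\dots,v_{j-1}$, the sum of $1/r_j$ over all choices of $v_j$ is at most $2KL^2$.
The expected number of sequences within one part and one layer is therefore at most $n(1600KL^5)^L\le(3200KL^5)^L$.
A part with $N>L$ vertices in one layer yields at least $(N-L)^L$ such sequences.
By Markov's inequality, with probability at least $1/2$ every such $N$ is at most $L+6400KL^5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $G$ is connected.

\subparagraph{Algorithm.}
We empty $G$ in steps.
A current component with one vertex is deleted.
For a larger component $G[X]$, we run Theorem~\ref{thm:cut} on $G[X]$ for $k=1,2,\dots$ until it returns a set $S$, and we delete $S$.
There is one cost function for each $u\in V(G)$ and $r\in[n]$.
It equals $1/(3kr)$ on $B(u,r)\cap X$ and zero elsewhere, where balls are taken in the original graph.
The system $\Lambda$ states that $\sum_{v\in X}d(u,v)\ge|X|/2$ for every $u\in X$.
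At the end, we apply Lemma~\ref{lem:layering} to the deleted sets, and then Observation~\ref{obs:elim}.

\subparagraph{Correctness.}
A ball of radius $r$ meets at most $3r$ layers of any layering.
So for $k=\ltw(G)$, fact (T1) gives a $1$-light set $S^*\subseteq X$ such that $\delta_{S^*}$ satisfies $\Lambda$.
Thus the search stops at some $k\le\ltw(G)$.
The returned set $S$ is $3k\beta$-sparse, where $\beta=O(L^{69})$.

Let $Y$ be the vertex set of a component of $G[X]\setminus S$, and let $u\in Y$.
Then
\[|X|/2\le\sum_{v\in X}d(u,v)\le|Y|/4+|X|-|Y|,\]
so $|Y|\le2|X|/3$.
Hence there are $O(L)$ steps, and $\tw(H)=O(\ltw(G)\beta L^6)=O(\ltw(G)L^{75})$.

\subparagraph{Time complexity.}
The algorithm makes $O(n^2)$ calls to Theorem~\ref{thm:cut} and one call to Lemma~\ref{lem:layering}.
\end{proof}

\section{Finding light separators in polynomial time}\label{sec:cut}

This section proves Theorem~\ref{thm:cut}.
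Let $V=V(G)$ and
\[\eps=1/L,\quad\kappa=1-\eps,\quad\lambda=L^2,\quad\rho=L^{-16},\quad q=L^{21},\quad\zeta=L^{-39},\quad Q=L^{270}.\]
Let $D$ be the least integer with $q^D\ge n^2$.
Then $D\le L$ and $Q^D=n^{O(1)}$.
We call a $1$-light set $S$ \emph{admissible} if $\delta_S$ satisfies $\Lambda$.

\subsection{The linear program}

The program is indexed by a rooted forest, whose elements we call \emph{nodes}.
A node $\pi$ has variables $d_\pi(u,v)$ and $x_\pi(v)$ for all $u,v\in V$, and a variable $M_\pi$, its \emph{mass}.
It also has a function $f_\pi$ on $V$, defined below, whose values are linear forms in the variables.
The constraints at $\pi$ are the following.
\begin{enumerate}[label=(L\arabic*)]
\item $d_\pi$ is a pseudometric, $d_\pi\le M_\pi$, and $0\le x_\pi\le M_\pi$.
\item $d_\pi(u,v)\le x_\pi(u)+x_\pi(v)$ for every $uv\in E(G)$.
\item $\sum_vw_\ell(v)x_\pi(v)\le M_\pi$ for every $\ell\in[m]$.
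\item $|f_\pi(u)-f_\pi(v)|\le d_\pi(u,v)$ for all $u,v\in V$.
\end{enumerate}
There is one root, of depth $0$, for every $(a,b)\in V^2$.
All roots have mass $q$ and share the same variables $d_0$ and $x_0$, and we require that $d_0/q$ satisfies $\Lambda$.
The function of the root $(a,b)$ is $\frac12(d_0(\cdot,a)-d_0(\cdot,b))$.

A child $\pi'$ of a node $\pi$ is specified by two fixed rational distributions $a,b$ on $V$.
Its function is
\[f_{\pi'}=\tfrac q2\bigl(d_\pi(\cdot,a)-d_\pi(\cdot,b)\bigr),\]
and it has the additional constraints
\begin{enumerate}[label=(L\arabic*),start=5]
\item $M_{\pi'}=q\,d_\pi(a,b)$ and $x_{\pi'}\le q\,x_\pi$.
\end{enumerate}
Informally, $\pi'$ keeps the cuts of $\pi$ that separate $a$ from $b$ and multiplies their weights by $q$.
Note that $M_{\pi'}\le qM_\pi$.

\begin{lemma}\label{lem:feasible}
If there is an admissible set $S$, then the program is feasible for every such forest.
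\end{lemma}
\begin{proof}
Let $\delta=\delta_S$.
From the roots down, set $d_\pi=M_\pi\delta$ and $x_\pi=M_\pi\mathbf 1_S$, with the masses given by (L5).
Only (L4) at a child needs an argument.
For vertices $a,b,u,v$ we have
\[|\delta(u,a)-\delta(u,b)-\delta(v,a)+\delta(v,b)|\le2\min\{\delta(a,b),\delta(u,v)\}=2\delta(a,b)\delta(u,v).\]
Averaging over $a$ and $b$ and multiplying by $qM_\pi/2$ gives (L4).
\end{proof}

Fix a solution and a node, and omit the subscript $\pi$.
For a nonempty $A\subseteq V$ and a sign $\pm$, let $P_A^\pm$ be the distribution on $V$ proportional to $\exp(-\lambda(d(A,u)\pm\kappa f(u)))$.
Define
\[F^\pm(A)=-\frac1\lambda\ln\sum_{u\in V}e^{-\lambda(d(A,u)\pm\kappa f(u))},\qquad c_A^\pm=F^\pm(A)-d(A,P_A^\pm).\]
The next lemma says that $F^\pm$ is close to $\pm\kappa f$, and that near $A$ it is very close to a shifted distance function.

\begin{lemma}\label{lem:smooth}
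For every $v\in V$, every nonempty $A\subseteq V$, and both signs,
\begin{enumerate}[label=(\roman*)]
\item $\pm\kappa f(v)-\eps\le F^\pm(v)\le\pm\kappa f(v)$,
\item $0\le d(v,P_A^\pm)+c_A^\pm-F^\pm(v)\le\lambda\,d(v,A)^2/2$, and
\item $d(A,P_A^\pm)\le1+L\,d(A,A)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (L4), the term $u=v$ is a largest term of the sum defining $F^\pm(v)$.
Since $(\ln n)/\lambda\le\eps$, this gives (i).

For (ii), draw $u$ from $P_A^\pm$ and let $Z=d(v,u)-d(A,u)$.
Then $|Z|\le d(v,A)$, and the expression in (ii) equals $\E Z+\lambda^{-1}\ln\E e^{-\lambda Z}$.
The two bounds are Jensen's inequality and Hoeffding's lemma.

For (iii), let $y(u)=d(A,u)\pm\kappa(f(u)-f(A))$.
By (L4), $y(u)\ge\eps d(A,u)$.
The distribution $P_A^\pm$ is proportional to $e^{-\lambda y}$ and has entropy at most $\ln n$, so $y(P_A^\pm)\le\min_uy(u)+\eps$.
Finally, $\min_uy(u)\le y(A)=d(A,A)$.
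\end{proof}

\subsection{Growing the forest}\label{sec:grow}

We build the forest in rounds, starting from the roots.
Every node $\pi$ has a set $U_\pi\subseteq V$, which only grows, a real \emph{capacity} $N_\pi\le n$, and a \emph{weight}
\[\omega(\pi)=Q^{2(D-\operatorname{depth}(\pi))}N_\pi^8.\]
Roots have $U_\pi=V$ and $N_\pi=n$.
Nodes also own clusters and gauges, defined next.
All these objects are \emph{live} until they are \emph{killed}.
Killing a node kills its descendants and everything they own, and killing a cluster kills its gauges.
The variables and constraints of killed nodes \emph{stay in the program}.
In the following definitions we fix a node and omit it from the notation.

\subparagraph{Clusters.}
Let $J=\lceil\log_2L\rceil$.
For each \emph{level} $i\in\{0,\dots,J\}$, put
\[\theta_i=2^{-2^i}\qquad\text{and}\qquad\rho_i=32^{J-i}\rho.\]
Then $\theta_{i+1}=\theta_i^2$, $\theta_JN\le1$, and $4\rho_0\le L^{-10}$.

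To \emph{build level $i$}, start with all vertices of $U$ unclustered.
While some $u\in U$ has at least $\theta_iN$ unclustered vertices within $d$-distance $\rho_i/2$, make these vertices a \emph{cluster of level $i$}.
This gives at most $1/\theta_i$ disjoint clusters of diameter at most $\rho_i$.
At level $J$, every vertex is clustered.
A cluster $A$ of level $i$ has weight $\omega(A)=\omega(\pi)\theta_i^3/Q$.

For such a cluster let $g_A(v)=d(v,A)-4\rho_i$, and let $g(v)$ be the minimum of $g_A(v)$ over the live clusters of all levels.
A vertex $v\in U$ \emph{follows} $A$ if $g_A(v)\le g(v)+\rho$.

\subparagraph{Gauges.}
A \emph{gauge} watches a quantity that depends on the solution.
It has a weight and a convex \emph{potential}.
There are two kinds.
\begin{itemize}
\item Each $(u,v)\in U^2$ has a gauge of weight $\omega(\pi)/N^2$ that watches $d(u,v)$.
Its potential is $d(u,v)^2$.
\item For each sign, a cluster $A$ has a gauge of weight $\omega(A)$ that watches $P_A^\pm$.
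Its potential is
\[2\lambda M+\ln\sum_{u\in V}\exp\bigl(-\lambda(d(A,u)\pm\kappa(f(u)-f(A)))\bigr).\]
\end{itemize}
By (L1) and (L4), the exponents lie in $[-2\lambda M,0]$.
So at every solution, each potential lies in $[0,(L^2+M)^2]$.

We measure distances between watched quantities in the $\ell_1$-norm.
A \emph{reading} is a rational number or distribution, of polynomial bit length, within $\zeta/8$ of the watched quantity.
A new gauge stores the current reading.
When an older gauge is \emph{checked} and the current reading differs from the stored one by more than $\zeta/2$, the gauge \emph{fires} and stores the current reading.
Thus after a check the stored reading is within $\zeta$ of the watched quantity, and between two consecutive firings that quantity moves by at least $\zeta/4$.
We write $p_A^\pm$ for the stored readings of a cluster $A$.

A vertex $v\in U$ is \emph{$i$-stale} if it joined $U$ after level $i$ was last built, or if at least $\zeta\theta_iN$ of the gauges $(v,u)$ have fired since then.

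\subparagraph{Algorithm.}
Let $\Phi_t$ be the weighted sum of the potentials of the gauges that are live at the start of round $t\ge1$.
If the program is infeasible, we report that there is no admissible set; this is correct by Lemma~\ref{lem:feasible}.
Otherwise, we compute a solution $z_t$ that minimizes $\Phi_t$ up to an additive error $t^{-2}$.
Using $z_t$, we then \emph{visit} the nodes that existed at the start of the round, parents before children, skipping those that have been killed.
Nothing is done at depth $D$.
A visit to any other node $\pi$ has four steps.
\begin{enumerate}[label=(\arabic*)]
\item Check the existing gauges of pairs, and create the missing ones.
\item At the first visit, build all levels.
At a later visit, find the least $i$, if any, such that at least $\zeta\theta_iN$ vertices are $i$-stale.
Kill the clusters of levels $i,\dots,J$ and the children that use them, and build these levels again.
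\item Create the gauges of new clusters, and check those of the other live clusters.
If a gauge of $A$ fires, kill the children that use $A$.
\item Consider every ordered pair $(A,B)$ of live clusters, possibly equal, with a common follower.
If it has no live child $\pi(A,B)$, create one with the distributions
\[a=\kappa p_A^++\eps A,\qquad b=\kappa p_B^-+\eps B,\]
an empty vertex set, and capacity $\min\{1,2\sqrt{\theta_i}\}\,N$, where $i$ is the larger of the two levels.
This child \emph{uses} $A$ and $B$.
In either case, add all common followers of $A$ and $B$ to $U_{\pi(A,B)}$.
\end{enumerate}
The algorithm stops after a round in which no node is created.

\begin{lemma}\label{lem:inv}
The following hold throughout the algorithm.
\begin{enumerate}[label=(\roman*)]
\item Whenever a node $\pi$ is visited, $M_\pi\le3q$.
\item In step~(4), every follower $v$ of a cluster $A$ of level $i$ satisfies $d(v,A)\le4\rho_i$.
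\item Every node $\pi$ satisfies $|U_\pi|\le N_\pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Statements (i) and (iii) hold for roots.
We assume them for $\pi$, and prove (ii) for $\pi$ and (i) and (iii) for its children.

Consider step~(4) of a visit to $\pi$, and fix a level $i$.
Fewer than $\zeta\theta_iN$ vertices are $i$-stale.
Let $A$ and $B$ be sets of at least $\theta_iN$ vertices that were in $U$ when level $i$ was last built, and let $v\in U$ not be $i$-stale.
Over the visits since that building, including the visit in which it happened, a distance whose gauge has not fired varies by at most $2\zeta$.
Any other distance varies by at most $3q$.
Since $2\zeta+2\zeta\cdot3q\le\rho$,
\begin{equation}\label{eq:stable}
d(v,A)\text{ and }d(A,B)\text{ each vary by at most $\rho$ over these visits.}
\end{equation}
In particular, if $v$ belongs to a cluster of level $i$, then in step~(4) of each of these visits
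\begin{equation}\label{eq:capture}
g(v)\le\rho_i+\rho-4\rho_i\le-2\rho_i.
\end{equation}

No vertex is $J$-stale, because $\zeta\theta_JN<1$.
So \eqref{eq:capture} gives $g(v)\le-2\rho$ for all $v\in U$, and (ii) follows.

For (i), consider a visit to a child $\pi(A,B)$.
When the child was created, $d(A,B)\le8\rho_0$ by (ii).
Applying \eqref{eq:stable} at the larger of the two levels, we now have $d(A,B)\le9\rho_0$.
Hence $d(A,A)$ and $d(B,B)$ are at most $18\rho_0$.
By Lemma~\ref{lem:smooth}(iii), both $d(A,a)$ and $d(B,b)$ are at most $1+18L\rho_0+3q\zeta$.
Therefore $d(a,b)\le3$, and the child has mass at most $3q$.

For (iii), it suffices to show that at most $2\sqrt{\theta_j}N$ vertices ever follow a cluster $B$ of level $j$.
This is trivial for $j=0$, so let $j=i+1$.
Consider step~(4) of a visit in which $B$ is live, and let $Y$ be the set of vertices that have followed $B$ so far.
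Neither level $i$ nor level $j$ has been rebuilt since $B$ was created.
Obtain $Y'$ from $Y$ by removing the fewer than $2\zeta\theta_iN$ vertices that are $i$-stale or $j$-stale.

Since $g_B\ge-4\rho_j>-2\rho_i+\rho$, inequality \eqref{eq:capture} shows that no vertex of $Y'$ belongs to a cluster of level $i$.
By (ii) and \eqref{eq:stable}, every $v\in Y'$ now satisfies $d(v,B)\le5\rho_j$.
If $Y'$ is nonempty, fix $u\in Y'$.
For all but at most $\zeta\theta_iN$ vertices $v\in Y'$, the gauge $(u,v)$ has not fired since level $i$ was built.
For these vertices, $d(u,v)\le10\rho_j+2\zeta\le\rho_i/2$ held at that time.
They were left unclustered, so there are fewer than $\theta_iN$ of them.
Thus $|Y|\le(1+3\zeta)\theta_iN\le2\sqrt{\theta_j}N$.
\end{proof}

\subsection{Bounding the number of rounds}

\begin{lemma}\label{lem:time}
The algorithm of Section~\ref{sec:grow} runs in polynomial time.
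\end{lemma}
\begin{proof}
We begin with two estimates on weights.
At any time, the live clusters of $\pi$ of levels $i,\dots,J$ have total weight at most
\begin{equation}\label{eq:wcl}
\sum_{j\ge i}\omega(\pi)\theta_j^2/Q\le2\omega(\pi)\theta_i^2/Q.
\end{equation}
A child that uses a cluster $A$ of level $i$ and a cluster of level $j$ has weight at most
\[256\,\omega(\pi)\min\{\theta_i,\theta_j\}^4/Q^2\le256\,\omega(A)\theta_j/Q.\]
There are at most $1/\theta_j$ live clusters of level $j$.
So all possible children $\pi(A,B)$ and $\pi(B,A)$, over the currently live clusters $B$, have total weight at most
\begin{equation}\label{eq:wch}
512(J+1)\omega(A)/Q\le L\omega(A)/Q.
\end{equation}
In particular, the live gauges of $\pi$ weigh at most $2\omega(\pi)$ in total, and its live children weigh at most $\omega(\pi)/Q$.

Suppose that $T\le2^{L^2}$ rounds have been completed.
Let $\Wn$ and $\Wc$ be the total weights of all nodes and all clusters created so far, and let $W=\Wn+\Wc$.
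Let $\Wf$ be the sum, over all firings so far, of the weight of the gauge that fired.
Let $W_0\le n^{10}Q^{2D}=n^{O(1)}$ be the total weight of the roots.

\begin{claim}\label{cl:create}
$W\le W_0+2L\zeta^{-2}Q^{-1}(W+\Wf)$.
\end{claim}
\begin{clproof}
Charge the creation of a child $\pi(A,B)$ to the latest event in which $A$ or $B$ was created or one of their gauges fired.
Both clusters were live at the end of that visit, and each ordered pair charges the event at most once.
By \eqref{eq:wch}, $\Wn\le W_0+LQ^{-1}(\Wc+\Wf)$.

Now consider a rebuilding of levels $i,\dots,J$ of $\pi$.
Since level $i$ was last built, either at least $\zeta\theta_iN/2$ vertices have joined $U$, or at least $\zeta^2\theta_i^2N^2/2$ gauges of pairs have fired.
For given $\pi$ and $i$, the first case occurs at most $2/(\zeta\theta_i)$ times, by Lemma~\ref{lem:inv}(iii).
In the second case the firings have weight at least $\zeta^2\theta_i^2\omega(\pi)/2$, and each firing is counted at most once for each $i$.
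Using \eqref{eq:wcl} and including the first visits, we obtain $\Wc\le L\zeta^{-2}Q^{-1}(\Wn+\Wf)$.
Adding the two bounds proves the claim.
\end{clproof}

\begin{claim}\label{cl:fire}
$\Wf\le L^{188}W$.
\end{claim}
\begin{clproof}
Let $\Psi_t$ be the contribution to $\Phi_t(z_t)$ of the gauges that survive round $t$.
Their nodes were visited in round $t$, so $0\le\Psi_t\le q^5W$ by Lemma~\ref{lem:inv}(i).
For $s<t$, let $K_{s,t}$ be the total weight of the nodes and clusters killed in rounds $s,\dots,t$.
Since no constraint is ever removed, $z_t$ restricts to a solution of the program of round $s$.
We first show that
\begin{equation}\label{eq:dead}
\Phi_s(z_t)\le\Psi_t+q^5K_{s,t}.
\end{equation}

Consider the live forest at the start of round $s$.
Those of its nodes that survive round $t$ have mass at most $3q$ in $z_t$.
A killed cluster $A$ of such a node contributes at most $2\omega(A)(4q)^2\le q^5\omega(A)$ to $\Phi_s(z_t)$.
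Every other killed gauge lies in the subtree of a killed node $\pi$ whose parent survives.
The nodes $k$ generations below $\pi$ in this forest have total weight at most $\omega(\pi)Q^{-k}$, and each has mass at most $3q^{k+2}$ in $z_t$.
So the subtree contributes at most
\[\sum_{k\ge0}2\omega(\pi)Q^{-k}(4q^{k+2})^2\le q^5\omega(\pi).\]
This proves \eqref{eq:dead}.

For a gauge $\Gamma$ in $\Phi_s$, let $\Delta_\Gamma(s,t)$ be the distance between the values of its watched quantity at $z_s$ and $z_t$.
Its potential $\varphi$ satisfies
\[\varphi(z_s)+\varphi(z_t)-2\varphi\bigl(\tfrac{z_s+z_t}2\bigr)\ge\Delta_\Gamma(s,t)^2/4.\]
Indeed, for a pair the left side is $\Delta_\Gamma(s,t)^2/2$.
For a cluster whose two distributions are $P$ and $P'$, it is
\[-2\ln\sum_u\sqrt{P(u)P'(u)}\ \ge\ \bigl\|\sqrt P-\sqrt{P'}\bigr\|_2^2\ \ge\ \|P-P'\|_1^2/4.\]
The midpoint is a solution of the program of round $s$, so its value under $\Phi_s$ is at least $\Phi_s(z_s)-s^{-2}$.
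Since $\Phi_s(z_s)\ge\Psi_s$, inequality \eqref{eq:dead} yields
\begin{equation}\label{eq:energy}
\frac14\sum_{\Gamma\text{ in }\Phi_s}\omega(\Gamma)\Delta_\Gamma(s,t)^2\le\Psi_t-\Psi_s+q^5K_{s,t}+2s^{-2}.
\end{equation}

Call $[k2^h,(k+1)2^h]\subseteq[1,T]$ a \emph{dyadic interval}.
For fixed $h$, the right sides of \eqref{eq:energy} over these intervals sum to at most $4q^5W$: the terms $\Psi$ telescope, and each round lies in at most two intervals.
There are at most $L^2$ values of $h$.
So the sum of $\omega(\Gamma)\Delta_\Gamma^2$ over all dyadic intervals and their gauges is at most $16L^2q^5W$.

The interval between two consecutive firings of $\Gamma$ splits into at most $2L^2$ dyadic intervals, and $\Gamma$ belongs to the objective at the start of each.
By the triangle and Cauchy--Schwarz inequalities, the values $\Delta_\Gamma^2$ over them sum to at least $\zeta^2/(32L^2)$.
The first firings of all gauges weigh at most $2W$.
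Hence $\Wf\le2W+512L^4q^5\zeta^{-2}W\le L^{188}W$.
\end{clproof}

Since $Q=L^{270}$, the two claims give $W\le W_0+W/2$, that is, $W\le2W_0$.
Every node has a nonempty vertex set, so it has weight at least $1$ by Lemma~\ref{lem:inv}(iii).
Thus there are at most $2W_0$ nodes.
Every round but the last creates a node, so $T\le2W_0+1<2^{L^2}$.
Therefore the algorithm stops after polynomially many rounds, and all programs have polynomial size.

It remains to compute $z_t$.
All variables lie in $[0,q^{D+1}]$, and $\Phi_t$ is convex with polynomially bounded first and second derivatives.
The Frank--Wolfe method~\cite{FW} therefore finds an exactly feasible point with error $t^{-2}$ by solving polynomially many linear programs.
\end{proof}

\subsection{Rounding the solution}

Fix the solution and the live forest at the end of the last round.
Every live node was visited in that round.
So every live node has mass at most $3q$.
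At every live node $\pi$ of depth less than $D$, we have $\|p_A^\pm-P_A^\pm\|_1\le\zeta$ for each cluster $A$, and all common followers of clusters $A$ and $B$ belong to the vertex set of a live child $\pi(A,B)$.

A \emph{task} is a triple $(\pi,R,\tau)$, where $\pi$ is a live node, $\emptyset\ne R\subseteq U_\pi$, and $\tau\in\mathbb R$.
A set $S$ \emph{solves} it if $G[R]\setminus S$ has no path from $\{f_\pi\le\tau-1\}$ to $\{f_\pi\ge\tau+1\}$.
In that case, add to $\{v\in V:f_\pi(v)\le\tau-1\}$ all components of $G[R]\setminus S$ that meet it, and call the result the \emph{side} of the task.
The side is contained in $\{f_\pi<\tau+1\}$, and no edge of $G[R]\setminus S$ has exactly one end in it.

Let $\eta=\eps/(2q)$ and $\gamma=(1+\eps)/q$.
The next lemma reduces a task to tasks at the children.

\begin{lemma}\label{lem:step}
Given a task $(\pi,R,\tau)$ of depth less than $D$, we can sample in expected polynomial time a family of tasks at children of $\pi$, whose vertex sets are subsets of $R$, such that the following hold.
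\begin{enumerate}[label=(\roman*)]
\item Each vertex lies in at most $L^2$ of these tasks, and in at most $e^{10\eps}/q$ of them in expectation.
\item If $S$ solves all of them and contains $\{v\in R:x_\pi(v)\ge\eta\}$, then $S$ solves $(\pi,R,\tau)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We omit the subscript $\pi$.
For every cluster $A$ and each sign, draw an independent exponential variable $\xi_A^\pm$ of rate $\mu=L^{19}$.
Define
\[\alpha_A^\pm(v)=\kappa\bigl(d(v,p_A^\pm)+c_A^\pm\bigr)+\eps g_A(v)-\xi_A^\pm,\qquad\alpha^\pm(v)=\min_A\alpha_A^\pm(v).\]
Let $Z^\pm(v)$ be the set of clusters $A$ with $\alpha_A^\pm(v)\le\alpha^\pm(v)+4\gamma$.
Repeat the sampling until all shifts are at most $4L/\mu$ and all sets $Z^\pm(v)$ have size at most $L$.
There are at most $n^2$ clusters, and $4\gamma\mu\le\eps$.
So by Lemma~\ref{lem:shift}, an attempt succeeds with probability at least $1-4n^{-2}\ge1-\eps$.

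Put
\[h_{AB}=\tfrac12(\alpha_A^+-\alpha_B^-),\qquad h=\tfrac12(\alpha^+-\alpha^-)=\min_A\max_Bh_{AB}.\]
Choose $\sigma$ uniformly from the interval with center $\kappa^2\tau$ and radius $1-4\eps$, and let
\[R_{AB}=\{v\in R:\ A\in Z^+(v),\ B\in Z^-(v),\ |h_{AB}(v)-\sigma|\le\gamma\}.\]

\begin{claim}\label{cl:approx}
Every $v\in R$ follows all clusters in $Z^+(v)\cup Z^-(v)$, and $|h(v)-\kappa^2f(v)|\le\eps$.
\end{claim}
\begin{clproof}
The numbers $3q\zeta$, $4L/\mu$, and $\lambda(4\rho_0)^2$ are $O(L^{-18})$, whereas $\eps\rho=L^{-17}$.
Also $|d(v,p_A^\pm)-d(v,P_A^\pm)|\le3q\zeta$.
Hence Lemma~\ref{lem:smooth}(ii) gives, for every cluster $A$,
\[\alpha_A^\pm(v)\ge\kappa F^\pm(v)+\eps g_A(v)-\eps\rho/4.\]
A cluster that attains $g(v)$ is within distance $4\rho_0$ of $v$, by Lemma~\ref{lem:inv}(ii).
Applying the upper bound of Lemma~\ref{lem:smooth}(ii) to it gives
\[\alpha^\pm(v)\le\kappa F^\pm(v)+\eps g(v)+\eps\rho/4.\]
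Since $4\gamma\le\eps\rho/2$, every $A\in Z^\pm(v)$ satisfies $g_A(v)\le g(v)+\rho$.
The two inequalities also show that $h(v)$ is within $\eps\rho/4$ of $\kappa(F^+(v)-F^-(v))/2$.
By Lemma~\ref{lem:smooth}(i), this number is within $\eps/2$ of $\kappa^2f(v)$.
\end{clproof}

So whenever $R_{AB}\ne\emptyset$, the child $\pi'=\pi(A,B)$ exists and $R_{AB}\subseteq U_{\pi'}$.
By the choice of its distributions, $f_{\pi'}-qh_{AB}$ is constant.
We output the task $(\pi',R_{AB},\tau')$, where $\tau'$ is defined by $f_{\pi'}-\tau'=q(h_{AB}-\sigma)$.

We prove (i).
A vertex $v$ lies in at most $|Z^+(v)||Z^-(v)|\le L^2$ tasks.
In a single attempt, the two factors are independent and each has mean at most $e^\eps$.
Given the shifts, $|h_{AB}(v)-\sigma|\le\gamma$ holds with probability at most $\gamma/(1-4\eps)$.
So the expected number of tasks containing $v$ is at most
\[\frac{e^{2\eps}}{1-\eps}\cdot\frac{\gamma}{1-4\eps}\le\frac{e^{10\eps}}q.\]

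We prove (ii).
Let $X_{AB}$ be the side of the task of $(A,B)$, or $\{h_{AB}\le\sigma-1/q\}$ if $R_{AB}$ is empty.
In both cases,
\[\{h_{AB}\le\sigma-1/q\}\subseteq X_{AB}\subseteq\{h_{AB}<\sigma+1/q\}.\]
Let $X=\bigcup_A\bigcap_BX_{AB}$.
Then $X$ satisfies the same inclusions with $h$ in place of $h_{AB}$.
If $v\in R$ and $f(v)\le\tau-1$, then Claim~\ref{cl:approx} gives $h(v)\le\kappa^2\tau-1+3\eps\le\sigma-\eps$, so $v\in X$.
Symmetrically, $v\notin X$ if $v\in R$ and $f(v)\ge\tau+1$.
It remains to show that no edge $uv$ of $G[R]\setminus S$ has $u\in X$ and $v\notin X$.

Suppose that $uv$ is such an edge.
Choose $A$ with $u\in\bigcap_BX_{AB}$, and then $B$ with $v\notin X_{AB}$.
By (L2), $d(u,v)<2\eta=\eps/q$.
All functions $h_{A'B'}$, and hence $h$, are $1$-Lipschitz with respect to $d$.
So at both $u$ and $v$ we have
\[\alpha_A^+-\alpha^-<2(\sigma+\gamma),\qquad\alpha^+-\alpha^->2(\sigma-\gamma),\qquad\alpha_A^+-\alpha_B^->2(\sigma-\gamma).\]
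These follow from the choice of $A$, from $v\notin X$, and from the choice of $B$, respectively.
They imply $\alpha_A^+-\alpha^+<4\gamma$, $\alpha_B^--\alpha^-<4\gamma$, and $|h_{AB}-\sigma|<\gamma$ at both vertices.
Thus $uv$ is an edge of $G[R_{AB}]\setminus S$ with exactly one end in $X_{AB}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cut}]
Run the algorithm of Section~\ref{sec:grow}, and assume that it ends with a solution.

\subparagraph{Algorithm.}
For $a\in V$, draw an independent exponential variable $\xi_a$ of rate $1/48$, and let $\alpha_a=d_0(\cdot,a)-\xi_a$ and $\alpha=\min_a\alpha_a$.
Let $Z(v)=\{a:\alpha_a(v)\le\alpha(v)+6\}$.
By Lemma~\ref{lem:shift}, we may resample until all shifts are at most $144L$ and all sets $Z(v)$ have size at most $L$.
For each root $\pi=(a,b)$ such that $R_{ab}=\{v:a,b\in Z(v)\}$ is nonempty, create the task $(\pi,R_{ab},\tau)$ with $f_\pi-\tau+1=(\alpha_a-\alpha_b)/2$.

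Start with $S=\{v:x_0(v)\ge\eta\}$.
For each task $(\pi,R,\tau)$ of depth less than $D$, add $\{v\in R:x_\pi(v)\ge\eta\}$ to $S$ and create new tasks by Lemma~\ref{lem:step}, using fresh randomness.
If no task of depth $D$ is created and $S$ is $\beta$-light, return $d_0/q$ and $S$.
Otherwise, repeat the rounding.

\subparagraph{Correctness.}
Suppose that no task of depth $D$ is created.
By Lemma~\ref{lem:step}(ii) and induction from the deepest tasks, $S$ solves every task.
Let $X_{ab}$ be the side of the task at the root $(a,b)$, or $\{\alpha_a\le\alpha_b\}$ if $R_{ab}$ is empty, and let $X_a=\bigcap_bX_{ab}$.
Then
\[\{\alpha_a=\alpha\}\subseteq X_a\subseteq\{\alpha_a<\alpha+4\}.\]
So the sets $X_a$ cover $V$.
Since $\alpha(v)\le\alpha_v(v)\le0$, each $X_a$ has $d_0$-diameter at most $2(144L+4)\le q/4$.

Suppose that an edge $uv$ of $G\setminus S$ has $u\in X_a$ and $v\notin X_{ab}$.
Then $d_0(u,v)<2\eta$, so $\alpha_a\le\alpha+5$ and $\alpha_b\le\alpha_a+1$ at both ends.
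Hence $u,v\in R_{ab}$, which contradicts the definition of a side.
Thus every component of $G\setminus S$ lies in some $X_a$, as required.

\subparagraph{Cost.}
Fix $\ell\in[m]$.
The \emph{cost} of a task $(\pi,R,\tau)$ is $\sum_{v\in R}w_\ell(v)x_\pi(v)$, which is at most $3q$ by (L3).
Let $C_j$ be the total cost of the tasks of depth $j$.
Then $C_0\le qL^2$.

Consider a task of cost $c$, and let $Y$ be the total cost of the tasks it creates.
By (L5) and Lemma~\ref{lem:step}(i), $Y\le3q^2L^2$ and $\E Y\le e^{10\eps}c$.
Let $\nu_0=\eps/(3q^2L^2)$.
For $0\le\nu\le\nu_0$ we have $\nu Y\le\eps$, so
\[\E e^{\nu Y}\le1+(1+\eps)\nu\,\E Y\le\exp(e^{11\eps}\nu c).\]
Tasks are processed independently.
Therefore, given the tasks of depth $j$, the mean of $e^{\nu C_{j+1}}$ is at most $\exp(e^{11\eps}\nu C_j)$.
Since $D\le1/\eps$, iterating gives
\[\E\exp(e^{-11}\nu_0C_j)\le\exp(\nu_0qL^2)\le e\qquad\text{for all }j\le D.\]
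By Markov's inequality, with probability $1-o(1)$ we have $C_j\le e^{11}\nu_0^{-1}\ln(mn)$ for all $j$ and $\ell$.
In that case, for every $\ell$,
\[w_\ell(S)\le\frac1\eta\Bigl(q+\sum_{j<D}C_j\Bigr)=O\bigl(q^3L^5\log(mn)\bigr)=O\bigl(L^{68}\log(mn)\bigr).\]
We take this bound as $\beta$.

\subparagraph{Time complexity.}
The expected number of tasks of depth $D$ is at most $nL^2(e^{10\eps}/q)^D\le e^{10}L^2/n$.
So an attempt succeeds with probability $1-o(1)$.
It creates at most $nL^{2j+2}$ tasks of depth $j\le D$, and this number is polynomial in $n$.
Together with Lemma~\ref{lem:time}, this completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:partition}]
If the optimum is zero, it is attained by the components of the graph of pairs with some $c_\ell^+(uv)>0$.
Otherwise, by trying polynomially many powers of two, we may assume that we know a number $B$ between the optimum and twice the optimum.

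Let $G$ be the complete graph on the ground set with every edge subdivided once.
Let $w_\ell$ be $c_\ell^+(uv)/B$ on the vertex subdividing $uv$, and zero on the original vertices.
Add one more cost function that exceeds $\beta$ on each original vertex and is zero elsewhere.
Let $\Lambda$ require $d(u,v)=1$ for the listed pairs, and $\sum_{uv}c_\ell^-(uv)(1-d(u,v))\le B$ for every $\ell$.
The subdivision vertices of the pairs separated by an optimal partition form an admissible set.

So Theorem~\ref{thm:cut} returns a set $S$ of subdivision vertices, and we partition the ground set by the components of $G\setminus S$.
A separated pair has its subdivision vertex in $S$, and any other pair has $d(u,v)\le1/4$.
Hence the listed pairs are separated, and every scenario costs at most $(\beta+4/3)B$.
\end{proof}

\section{Hardness for \textsc{Product Structure}}\label{sec:hard}

Both reductions in this section use many parallel paths to force two distant vertices into a common bag.

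The \emph{bandwidth} of a graph is the least $b$ such that its vertices can be ordered with adjacent vertices at most $b$ positions apart.
Dubey, Feige, and Unger~\cite{DFU} proved that it is \NP-hard to approximate the bandwidth within any constant factor.
The embedding below is like the one given for subdivided cliques in~\cite{MSS}.

\begin{proof}[Proof of Theorem~\ref{thm:hard}(i)]
Let $N$ be a graph on $p\ge2$ vertices, and let $b\in[p-1]$.
Construct $G$ from the set $V(N)$ by joining every two vertices with $c(3p+1)+1$ internally disjoint paths.
The paths have length $b+1$ if the two vertices are adjacent in $N$, and length $p$ otherwise.

Suppose that $N$ has bandwidth at most $b$.
Let $H$ be a subdivided star with center $o$ and a long leg for each path.
Map the $i$th vertex of an optimal ordering to $(o,i)$.
A path between $(o,i)$ and $(o,j)$, where $i<j$, has length at least $j-i+1$.
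Route it out along its own leg in layer $i$, across to layer $j$, and back, cutting one corner diagonally if the parity requires it.
This realizes every length that is at least $j-i+1$, so $\rtw(G)\le1$.

Conversely, suppose that $\ltw(G)\le c$.
The radius of $G$ is at most $3p/2$, so every bag has at most $c(3p+1)$ vertices.
By (T2) and (T3), some bag contains $V(N)$, so each layer has at most $c$ vertices of $N$.
Ordering them by layer shows that $N$ has bandwidth at most $c(b+2)\le3cb$.

Thus the least $b$ accepted by a distinguishing algorithm approximates the bandwidth within a factor $3c$.
\end{proof}

For part~(ii), let $N$ be a graph with distinct vertices $s$ and $t$, and let $\mathcal T$ be a family of subsets of $E(N)$.
A \emph{cut} is a set $F$ of edges that separates $s$ from $t$.
Its \emph{load} is the largest size of $F\cap T$ with $T\in\mathcal T$.
The next lemma shows that cuts with many cost functions are unavoidable in \textsc{Product Structure}.

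\begin{lemma}\label{lem:reduction}
Given $N$, $\mathcal T$, and an integer $c\ge2$, we can construct a graph $G$ in time polynomial in $|V(N)|+|\mathcal T|+c$ such that
\begin{enumerate}[label=(\roman*)]
\item if some cut has load at most $k$, then $\rtw(G)\le k+4$, and
\item if every cut has load at least $c$, then $\ltw(G)\ge c/3$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $p=|V(N)|$, and take \emph{terminals} $y_1,\dots,y_c$.
For all $i<j$, take $cp$ copies of $N$ in which $s=y_i$ and $t=y_j$.
In each copy, replace each edge $e=uv$ by vertices $(e,T)$ adjacent to $u$ and $v$, one for every $T\in\mathcal T$ that contains $e$.
Call this graph $G_0$.
Partition its vertices into classes $Z_1,\dots,Z_m$ of three kinds:
\begin{itemize}
\item the set of terminals;
\item for each $v\in V(N)\setminus\{s,t\}$, the set of all copies of $v$;
\item for each copy of $N$ and each $T\in\mathcal T$, the set of vertices $(e,T)$ in that copy.
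\end{itemize}
To obtain $G$, add a path $z_1\cdots z_{2m}$ and join $z_{2i}$ to all of $Z_i$.
Then replace each edge of $G_0$ between $Z_i$ and $Z_j$ by $c(4m+1)$ internally disjoint paths of length $2|i-j|$.

For (i), let $F$ be a cut of load at most $k$.
Put $Z_i$ in layer $2i$ and $z_j$ in layer $j$, and let each new path pass through consecutive layers.
First delete $z_1,\dots,z_{2m}$.
In the next $k$ steps, delete all $(e,T)$ with $e\in F$, at most one from each class per step.
Now each component has at most one terminal.
In four more steps, delete the terminals, the other copies of vertices of $N$, the remaining vertices $(e,T)$, and the interiors of the paths.
Each step takes at most one vertex per layer from each component.
Observation~\ref{obs:elim} gives $\rtw(G)\le k+4$.

For (ii), consider a layering and a tree-decomposition in which every bag has fewer than $c/3$ vertices per layer.
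Each class lies in three layers, so a bag has fewer than $c$ vertices of each class.
Every vertex is within distance $2m$ of $z_m$, so a bag has fewer than $c(4m+1)$ vertices.
By (T2), the ends of each edge of $G_0$ share a bag.
Hence restricting the bags gives a tree-decomposition of $G_0$.

No bag contains all terminals.
By (T3) and (T2), some subset $S$ of a bag avoids two terminals and separates them in $G_0$.
In one of the $cp$ copies of $N$ between these terminals, no vertex of $N$ belongs to $S$.
In this copy, let $F$ be the set of edges $e$ such that all vertices $(e,T)$ belong to $S$.
Then $F$ is a cut, so $|F\cap T|\ge c$ for some $T$.
Thus $S$ contains $c$ vertices of one class, a contradiction.
\end{proof}

The gap amplification in the following proof follows Kasperski and Zieli\'nski~\cite{KZ}.

\begin{proof}[Proof of Theorem~\ref{thm:hard}(ii)]
Let $\varphi$ be a 3-CNF formula with $p$ clauses.
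Let $N_1$ consist of $p$ internally disjoint $s$-$t$ paths of length three, one for each clause, with edges labeled by the literals of that clause.
Let $\mathcal T_1$ be the family of pairs of edges with complementary labels.
Obtain $N_{h+1}$ from $N_1$ by replacing every edge by a copy of $N_h$.
A member of $\mathcal T_{h+1}$ is obtained by choosing $\{e,e'\}\in\mathcal T_1$ and taking the union of one member of $\mathcal T_h$ from each of the two corresponding copies.
Then $N_h$ and $\mathcal T_h$ have size $p^{O(2^h)}$.

If $\varphi$ is satisfiable, choose one true literal from each clause.
This gives a cut of $N_1$ of load at most $1$, and using it recursively gives such a cut of $N_h$.

If $\varphi$ is unsatisfiable, then every cut of $N_1$ contains a member of $\mathcal T_1$.
Given a cut of $N_{h+1}$, the edges of $N_1$ whose copies are cut form a cut of $N_1$.
By induction, every cut of $N_h$ contains a member of $\mathcal T_h$, and so has load $2^h$.

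Apply Lemma~\ref{lem:reduction} with $c=2^h=\Theta((\log p)^{1/\alpha})$.
The resulting graph $G$ has $n\le p^{O(c)}$ vertices, which is quasi-polynomial in $p$.
If $\varphi$ is satisfiable, then $\rtw(G)\le5$; otherwise $\ltw(G)\ge c/3$.
Finally, $\log n=O(c^{1+\alpha})$, so $(\log n)^{1-\alpha}=O(c^{1-\alpha^2})<c/3$ for large $p$.
\end{proof}

\section{Concluding remarks}\label{sec:end}

Theorems~\ref{thm:main} and~\ref{thm:hard} determine the approximability of \textsc{Product Structure} up to the exponent of the logarithm, but the two exponents are far apart.
Almost all of the loss comes from Theorem~\ref{thm:cut}.

\begin{question}
What is the infimum of all $C$ such that row tree-width has a polynomial-time $O(\log^Cn)$-approximation?
What is it for robust $s$-$t$ cut?
\end{question}

Both of our reductions rely on vertices of large degree, so they leave the following case of the question from~\cite{AIKL} open.

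\begin{question}
Is there a function $f$ and an algorithm that embeds every graph $G$ of maximum degree $\Delta$ into $H\boxtimes P$ with $\tw(H)\le f(\rtw(G),\Delta)$, in polynomial time for fixed $\rtw(G)$ and $\Delta$?
\end{question}

\end{document}
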